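\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defin}[prop]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Av}{\mathbf E}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
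\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Many bad primes for CM curves]{The number of primes of bad reduction of a genus $2$ curve with CM jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus $2$ over $\Qbar$ whose jacobian has complex multiplication, and let $\Delta$ be the discriminant of the centre of its endomorphism ring. We show that $C$ has stable bad reduction above at least $\Delta^c$ rational primes once $\Delta$ is large. The constants are absolute and effective, and nothing is assumed about the CM algebra or the order. In particular, only finitely many such curves have a bounded number of bad primes. The proof bounds the local terms of the Faltings height by a sieve along the Galois orbit.
\end{abstract}

\maketitle
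\tableofcontents

\section{Introduction}

Curves are smooth, projective and geometrically connected. Let $C$ be a curve of genus $2$ over $\Qbar$. We call a rational prime $p$ \emph{bad} for $C$ if $C$ fails to have potentially good reduction at some place above $p$, and we write $S(C)$ for the set of bad primes. We say that $C$ has CM if $\End(\Jac C)\otimes\Q$ contains a commutative semisimple algebra of dimension $4$. In this case $\Delta(C)$ denotes the absolute value of the discriminant of the centre of $\End(\Jac C)$.

A CM jacobian has potentially good reduction everywhere, by Serre and Tate \cite{ST}. The curve itself may still degenerate to two elliptic curves meeting at a point. Our main result says that this happens at many primes.

\begin{thm}\label{thm:main}
There are effectively computable absolute constants $c>0$ and $\Delta_0$ with the following property. If $C$ is a CM curve of genus $2$ over $\Qbar$ with $\Delta(C)\ge\Delta_0$, then
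\[
\#S(C)\ge \Delta(C)^{c}.
\]
In particular, for every $n$ there are only finitely many isomorphism classes of CM curves of genus $2$ with at most $n$ bad primes.
\end{thm}

Habegger and Pazuki \cite[Theorem 1.1]{HP} proved that only finitely many $C$ have $S(C)=\emptyset$, provided that $\End(\Jac C)$ is the maximal order of a cyclic quartic field containing a fixed real quadratic field. Frey, Le Fourn and Lorenzo Garc\'ia \cite{FLL} made this explicit under the Generalised Riemann Hypothesis. The introduction of \cite{HP} conjectures an extension to non-maximal orders. It also asks whether the real field may vary, and whether a finite set of bad primes may be allowed. Theorem \ref{thm:main} settles all of these questions in genus $2$, for simple and non-simple jacobians alike.

In the other direction, the bad primes are bounded by a power of $\Delta$. For maximal orders see Goren and Lauter \cite{GL}, and Lorenzo Garc\'ia, Ritzenthaler and Rodr\'iguez Villegas \cite{LRR}. So the lower bound is best possible apart from the value of $c$.

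There are related results on singular moduli. Habegger \cite{Hab} showed that only finitely many are units, and Bilu, Habegger and K\"uhne \cite{BHK} that none is. Li \cite{Li} treated their differences, and Herrero, Menares and Rivera-Letelier \cite{HMR} treated $S$-units.

We follow the strategy of \cite{HP}, which is to compare a lower bound for the stable Faltings height $h(\Jac C)$ with its decomposition into local terms. The lower bound comes from the averaged Colmez formula \cite{AGHM,YZ}. We extend it to all orders by means of the Hodge--Tate map. The use of integral $p$-adic Hodge theory for this purpose is due to Mocz \cite{Mocz}.

The local terms are estimated in \cite{HP} by equidistribution and subconvexity on a fixed Hilbert modular surface. We use neither. The Galois orbit of $\Jac C$ is the orbit of a quadratic lattice of rank $5$ under a torus, as in the work of Bruinier, Kudla and Yang \cite{BKY}. At every place, finite or infinite, the local term is controlled by the mean number of vectors of norm $1$ along such an orbit. We bound this mean in two ways. The first bound loses a factor $\Delta^\epsilon$ but holds for all lattices. The second comes from an upper bound sieve and loses only the ratio of a truncated Euler product to an $L$-value. This ratio is large only if there is a Siegel zero, and then the height is larger by the same factor. Sieves were applied to orbits of CM points by Khayutin \cite{Kh}, and a direct count of conjugates replaces equidistribution in \cite{BHK}.

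The archimedean part of the argument gives the next result. It removes all restrictions on the endomorphism ring from Theorem 1.3 of \cite{HP}. We write $\Delta^0_{\rm min}$ for the minimal discriminant ideal of \cite[Definition 4.4]{HP}.

\begin{thm}\label{thm:disc}
Let $C$ be a CM curve of genus $2$ over a number field $k$. Suppose that $C$ has a rational Weierstrass point and that $\Jac C$ has good reduction everywhere. Put $h_{\rm fin}=[k:\Q]^{-1}\log \Nm(\Delta^0_{\rm min}(C))$. Then
\[
\log\Delta(C)\ll \max\{1,h(\Jac C)\}\ll 1+h_{\rm fin}
\]
with absolute constants. If $\Jac C$ is simple and $\Delta(C)\ge\Delta_0$, then
\[
h_{\rm fin}=\bigl(60+O(1/\log\Delta(C))\bigr)\,h(\Jac C).
\]
\end{thm}

Two questions remain open. Our exponent $c$ is very small, and we do not determine its optimal value. Nor do we list the CM curves without bad primes.

Theorem \ref{thm:main} does not extend to genus $3$. The jacobian of $y^4=x(x-1)(x-\lambda)$ is isogenous to the product of the Legendre curve with parameter $\lambda$ and two elliptic curves with $j=1728$; see \cite{HS}. If $\lambda$ is any CM parameter, then $\lambda$ and $1-\lambda$ are units outside $2$. So this CM curve has no odd bad prime.

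Section \ref{sec:not} fixes notation. Section \ref{sec:av} describes the lattices attached to a CM abelian surface and to its reductions, and Section \ref{sec:height} treats the Faltings height. The two mean value estimates are proved in Section \ref{sec:count}. We apply them at the infinite places in Section \ref{sec:arch}, and we complete the proofs in Section \ref{sec:proofs}.

\section{Notation}\label{sec:not}

We take $\Qbar\subset\C$. The letters $p$ and $\ell$ denote primes, and $(n)_p$ is the $p$-part of a non-zero rational number $n$. Implied constants are absolute, except that they may depend on $\epsilon$ and on parameters that we indicate.

A lattice $\Gamma$ in a rational quadratic space is \emph{integral} if $\langle\Gamma,\Gamma\rangle\subset\Z$. We put $Q(x)=\langle x,x\rangle$ and $\Gamma_\ell=\Gamma\otimes\Z_\ell$. The dual lattice is $\Gamma^\vee$, and $d(\Gamma)=\covol(\Gamma)^2$ is the absolute value of the Gram determinant. We use the following standard facts.

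\begin{enumerate}
\item[(F1)] If $B$ is a set of primes with product $X^{O(1)}$, then $O(1)^{\#B}\ll X^\epsilon$. There are $\ll X^\epsilon$ integers up to $X^{O(1)}$ composed of primes in $B$.
\item[(F2)] A euclidean lattice $\Gamma$ has $\ll\covol(\Gamma\cap U)^{-1}$ points in a ball of radius $O(1)$ about $0$, where $U$ is the span of these points.
\item[(F3)] Let a polynomial in one variable have degree at most $2$ and be non-constant modulo $\ell$. Then its roots modulo $\ell^k$ lie in at most two classes modulo $\ell^{\lceil k/2\rceil}$.
\end{enumerate}

Let $f$ be a polynomial map on a coset $\cC$ of a $\Z_\ell$-lattice. Its \emph{density} at a regular value is the density there of the image of the Haar probability measure on $\cC$. Gauss sums give the following.

\begin{enumerate}
\item[(F4)] Let $\cC=x+\Gamma$ lie in an integral $\Z_\ell$-lattice, where the Gram matrix of $\Gamma$ has elementary divisors $d_1\mid\dots\mid d_u$. The density of $Q$ at $1$ is $\sum_{i\ge0}A_i$, where $A_0+\dots+A_i$ is the density modulo $\ell^i$ and
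\[
|A_i|\ll \ell^{i(1-u/2)}\prod_{\nu=1}^u\gcd(\ell^i,d_\nu)^{1/2}.
\]
For odd $\ell$ we have $A_i=0$ unless some $x^*\in\cC$ satisfies $\langle x^*,\Gamma\rangle\subset\ell^i\Z_\ell$ and $Q(x^*)\equiv1\bmod \ell^{i-1}$. If $Q(x^*)\not\equiv1\bmod\ell^i$, the bound improves by $\ell^{-1/2}$, and by $\ell^{-1}$ when $\ell^i\mid d_1$. For $\ell=2$ the vanishing criterion holds with $i-O(1)$ in both exponents.
\end{enumerate}

\section{Abelian surfaces}\label{sec:av}

\subsection{The Humbert lattice}

Let $A$ be a principally polarised abelian surface over $\Qbar$, and let $H=H_1(A(\C),\Z)$. Put
\[
L=\{2f-\tfrac12\tr f;\ f\in\End(H)\text{ self-adjoint}\},\qquad \langle x,y\rangle=\tfrac14\tr(xy).
\]
In suitable coordinates $L=\Z^5$ and $Q(a,b,c,d,e)=b^2-4ac-4de$. So $L$ is integral and $d(L)=16$. The Hodge classes in $V=L\otimes\Q$ form a positive definite subspace $V_0$, and $L_0=L\cap V_0$ comes from the self-adjoint endomorphisms of $A$.

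We recall two facts due to Humbert; see \cite{BW}. The surface $A$ is a polarised product if and only if $L_0$ represents $1$. If $w\in L_0$ is primitive and $Q(w)=N^2$, then the images $\cE_\pm$ of $w\pm N$ are elliptic curves, and $\cE_+\times\cE_-\to A$ has degree $N^2$.

From now on $A=\Jac C$ has CM and $\Delta=\Delta(C)$. Let $K$ be the centre of $\End(A)\otimes\Q$, with real and imaginary parts $K^\pm$, and let $\cO=K\cap\End(A)$. The Hodge structure $W=V_0^\perp$ is a line over its endomorphism field $E$, which is a CM field \cite{Zar}. Let $F$ be the real subfield of $E$ and $\chi$ the character of $E/F$. The image of the Mumford--Tate group in ${\rm SO}(V)$ is the torus $T$ of elements of relative norm $1$ in $E$, and $E$ is the reflex field.

We have $[E:\Q]=[K:\Q]$. This degree is $2$ if $A$ is isogenous to a square, and $4$ otherwise. We speak of the \emph{quadratic} and the \emph{quartic} case. The Hodge group is the norm $1$ torus of $K$, and it is isogenous to $T$. Hence $\ad:K^-\to E^-$ is an isomorphism and $L(s,\chi)=\zeta_K(s)/\zeta_{K^+}(s)$.

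\begin{defin}
A \emph{CM lattice} is an integral lattice $\Lambda$ of rank $5$ with a decomposition $\Lambda\otimes\Q=V=V_0\perp W$ of the following kind. The space $V_0$ is positive definite, and $W$ is a line over a CM field $E$. On $W$ we have $Q=\Tr_{F/\Q}Q_F$ for a non-zero hermitian form $Q_F:W\to F$.
\end{defin}

For such a lattice we write $x=x_0+x_W$, $\Lambda_0=\Lambda\cap V_0$ and $\Lambda_W=\Lambda\cap W$. We let $P$ be the projection of $\Lambda$ to $W$, and $\tilde D=\tilde D(\Lambda)$ the discriminant of the order $\{a\in F;\ aP\subset P\}$. The \emph{size} of $\Lambda$ is $2d(\Lambda)d(\Lambda_0)d(\Lambda_W)$ times the absolute discriminant of $\{a\in E;\ a\Lambda_W\subset\Lambda_W\}$. Note that $\tilde D$ divides a fixed power of the size. We use the $T$-invariant norm
\[
|x|^2=Q(x_0)+\sum_{\varphi:F\to\mathbb R}|\varphi(Q_F(x_W))|.
\]
Each $t\in T(\mathbb A_f)$ gives a lattice $t\Lambda$. The symbol $\Av$ denotes the mean over $t\in T(\Q)\backslash T(\mathbb A_f)$.

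\begin{lem}\label{lem:size}
The CM lattice $L$ has size $\Delta^{O(1)}$, and $\Delta\ll(d(L_0)\tilde D(L))^{O(1)}$.
\end{lem}

\begin{proof}
By Minkowski's theorem, $K^-$ has a basis of elements $a_i\in\cO$ with conjugates of modulus $\Delta^{O(1)}$. The operators $\ad a_i$ preserve $L$, kill $V_0$, and generate an order of discriminant $\Delta^{O(1)}$ in $E$. The projection to $V_0$ is a polynomial in $\ad a_1$ with denominator $\Delta^{O(1)}$. This proves the first claim.

For the second, identify $\mathfrak{sp}(H\otimes\Q)$ with $\wedge^2V$. In the quadratic case $K^-=\wedge^2W$. In the quartic case let $\Z[q]$ be the order of $P$ in $F$. Then $(q\otimes1+1\otimes q-\Tr q)^2/\tilde D$ projects $\wedge^2W$ onto $K^-$. In both cases the orthogonal projection to $K^-$ has denominator $\ll(d(L_0)\tilde D)^{O(1)}$. So the lattice $\cO\cap K^-$, with the definite form $-\tr(a^2)$, has discriminant bounded in the same way. A reduced basis generates a suborder of $\cO$ whose discriminant satisfies the required bound.
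\end{proof}

\subsection{The Galois orbit}\label{sec:galois}

Let $\sigma\in\Gal(\Qbar/E)$ correspond to the finite id\`ele $s$ of $E$. By the main theorem of complex multiplication \cite[Theorem 18.6]{Shi}, the lattice of $A^\sigma$ is $tL$ with $t=(s/\bar s)^{\pm1}$. The homomorphism $\sigma\mapsto t$ maps onto $T(\Q)\backslash T(\mathbb A_f)$, by Hilbert's Theorem 90. So the mean over $\Gal(\Qbar/E)$ is $\Av$.

The conjugates of $A$ over $\Q$ fall into at most four such orbits. They share $\Delta$, $L_0$, $\tilde D$, the size and $L(s,\chi)$. We always estimate one orbit at a time.

\subsection{Reduction}

Fix an embedding $\Qbar\to\C_p$, and let $\mathcal A$ be the abelian scheme over $\cO_{\C_p}$ that extends $A$. For $k\ge1$ put $a_k=k-1+2/(p-1)$.

\begin{lem}\label{lem:red}
Suppose that $\mathcal A$ is a polarised product modulo $p^{a_k}$. Then there is a positive definite CM lattice $\Lambda$, with the same field $E$ as $L$, with the following properties.
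\begin{enumerate}
\item[(i)] We have $\Lambda_0=L_0$, and $\Lambda_\ell\cong L_\ell$ compatibly with $T$ for $\ell\ne p$. The size of $\Lambda$ is $\Delta^{O(1)}$.
\item[(ii)] We have $p^k\mid d(\Lambda\cap U)$ for every rational subspace $U\supset W$. If $p$ is odd, then $p^{2k}\mid d(\Lambda)$.
\item[(iii)] The proportion of $\sigma\in\Gal(\Qbar/E)$ for which $A^\sigma$ is a polarised product modulo $p^{a_k}$ is at most $\Av\,\#\{x\in t\Lambda\smallsetminus V_0;\ Q(x)=1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=a_k$. Let $\Lambda$ consist of the elements $2f-\frac12\tr f$, where $f$ is a self-adjoint endomorphism of $\mathcal A\bmod p^a$. It is integral and positive definite.

As $a>1/(p-1)$, Grothendieck--Messing theory \cite{Mes} applies. Endomorphisms modulo $p^a$ act on $H_{\rm dR}=H_1^{\rm dR}(\mathcal A)$ and preserve the Hodge filtration modulo $p^a$. They lift to $\mathcal A$ exactly if they preserve it. So an endomorphism lifts if a multiple does, and $\Lambda_0=L_0$.

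An idempotent modulo $p^a$ gives $x\in\Lambda$ with $Q(x)=1$. Since $A$ is a jacobian, $x\notin V_0$. For $\ell\neq p$ the Tate module embeds $\Lambda_\ell$ as a saturated sublattice of $L_\ell$. The orthogonal complement of $V_0$ in $\Lambda\otimes\Q$ is non-zero and stable under $\ad K^-$, so it is a line over $E$. Hence $\Lambda$ has rank $5$ and $\Lambda_\ell=L_\ell$. Take $a_i$ as in the proof of Lemma \ref{lem:size}. Then $L_0$ and the vectors $(\ad a_i)x$ and $(\ad a_i)(\ad a_j)x$ span a full sublattice of discriminant $\Delta^{O(1)}$. This proves (i).

Let $e$ be a primitive self-adjoint endomorphism of $H_{\rm dR}$ whose kernel and image are the Hodge filtration. It is isotropic and orthogonal to $V_0$, and $\langle e,\Lambda\rangle\equiv0\bmod p^a/2$. Express $e$ in a basis of $\Lambda\cap U$. Some coefficient has absolute value at least $1$, so the Gram matrix has a primitive kernel vector modulo $p^a/2$. Its determinant is an integer, hence divisible by $p^k$. For odd $p$ the form on $\Lambda$ modulo $p^a$ factors through $e^\perp/e$, which has rank $3$. So two elementary divisors are divisible by $p^k$, and (ii) follows.

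For (iii) we may assume by weak approximation that $\sigma$ corresponds to an id\`ele trivial at $p$. Then $A$ and $A^\sigma$ are related by a quasi-isogeny of degree prime to $p$, which extends over $\cO_{\C_p}$. So the lattice attached to $A^\sigma\bmod p^a$ is $t\Lambda$.
\end{proof}

\section{Faltings height}\label{sec:height}

\subsection{Truncated Euler products}

Let $\chi$ be the character of a quadratic extension $E/F$ with $[E:\Q]\le4$. Let $f_\chi$ be the conductor of $L(s,\chi)$ over $\Q$, and $\xi(s)$ the completed $L$-function. With $\rho$ running over the zeros of $\xi$, put
\[
\cH=\frac{\xi'}{\xi}(1)=\sum_\rho{\rm Re}\frac1{1-\rho}>0,\qquad \Pi(y)=\prod_{\ell\le y}L_\ell(1,\chi).
\]

\begin{lem}\label{lem:euler}
We have $\log f_\chi\ll1+\cH$. If $y\ge2$ and $|\Delta_E|\le y^\alpha$, then
\[
\Pi(y')\ll_\alpha\Pi(y)\quad(y'\ge y),\qquad \Pi(y)\ll_\alpha L(1,\chi)\Bigl(1+\frac{\cH}{\log y}\Bigr).
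\]
\end{lem}

\begin{proof}
Pairing $\rho$ with $1-\bar\rho$ gives $\cH\gg\sum_\rho(1+(\im\rho)^2)^{-1}\gg\xi'(2)/\xi(2)$. The last expression is $\frac12\log f_\chi+O(1)$.

Put $s=1+1/\log y$. Mertens' estimate gives $\Pi(y)\asymp L(s,\chi)$, so
\[
\frac{\Pi(y)}{L(1,\chi)}\asymp_\alpha\frac{\xi(s)}{\xi(1)}=\prod_\rho\frac{|s-\rho|}{|1-\rho|}.
\]
The right side increases with $s$, which proves the bound for $\Pi(y')$. By \cite[Lemma 3]{Sta}, all zeros but at most one real zero satisfy $|1-\rho|\gg_\alpha1/\log y$. For these the logarithm of the factor is $\ll_\alpha(s-1){\rm Re}\frac1{s-\rho}$, and the sum is $\ll_\alpha(s-1)\xi'(s)/\xi(s)\ll_\alpha1$. The remaining factor is at most $1+(s-1)\cH$.
\end{proof}

\subsection{A lower bound for arbitrary orders}

\begin{prop}\label{prop:height}
If $\Delta$ is large, then $h(A)\gg\cH+\log\Delta$.
\end{prop}

\begin{proof}
Let $k$ be the splitting field of $K$, and let $\pi\in K\otimes k$ and $\bar\pi=1-\pi$ be the projectors of the Hodge decomposition. For a lattice $\Gamma\subset H\otimes\Q$ put $\Gamma_k=\Gamma\otimes\cO_k$ and
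\[
I(\Gamma)=[\pi\Gamma_k\oplus\bar\pi\Gamma_k:\Gamma_k].
\]
This index is invariant under $K^\times$, and $I(\Gamma+\Gamma')I(\Gamma\cap\Gamma')\le I(\Gamma)I(\Gamma')$. So the lattices that minimise $I$ are closed under sums, and one of them is an $\cO_K$-module. All $\cO_K$-lattices are locally isomorphic. Hence $H'=\cO_KH$ satisfies $I(H')\le I(H)$. Clearly $I(H')\le|\Delta_K|^{O(1)}$.

Each primitive idempotent of $K\otimes k$ is a product of at most two Galois conjugates of $\pi$. Therefore $I(H)^2\cO_K\subset\cO$, and
\begin{equation}\label{eq:cond}
\log\Delta\ll\log|\Delta_K|+\log\bigl(I(H)/I(H')\bigr).
\end{equation}

Let $A'$ be the surface with lattice $H'$. The isogeny $A\to A'$ has degree $n=[H':H]$, which divides a power of $\Delta$. Consider the Hodge--Tate map $T_pA\otimes\cO_{\C_p}\to\omega_{\mathcal A^\vee}$. By a theorem of Fargues \cite{Far}, see also \cite{PS}, its cokernel is killed by $p^{1/(p-1)}$ for odd $p$ and by $4$ for $p=2$. The map is functorial, so after inverting $p$ it is the projection given by $\pi$ or $\bar\pi$. Apply Faltings' isogeny formula \cite[Lemma 5]{Fal} to the dual isogeny, and recall that $h$ is invariant under duality. We get
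\begin{align*}
h(A)-h(A')&=\tfrac12\log n-\frac{\log[\pi H'_k:\pi H_k]}{[k:\Q]}+O\Bigl(\sum_{p\mid\Delta}\frac{\log p}p\Bigr)\\
&=\frac{\log(I(H)/I(H'))}{2[k:\Q]}+O(\log\log\Delta).
\end{align*}

If $A'$ is simple, the four CM types of $K$ are conjugate. So the averaged Colmez formula \cite{AGHM,YZ} reads
\[
h(A')=-\tfrac12\frac{L'}{L}(0,\chi)-\tfrac14\log f_\chi+O(1)=\tfrac12\cH+O(1).
\]
Otherwise $A'$ is a product of elliptic curves with maximal orders, and the Chowla--Selberg formula gives $h(A')\ge\frac12\cH-O(1)$. Since $f_\chi\ge|\Delta_K|^{1/2}$, the claim follows from Lemma \ref{lem:euler} and \eqref{eq:cond}.
\end{proof}

Write $h=h(A)$. For large $\Delta$ and $Y=\Delta^\theta$ with $\theta>0$ we obtain
\begin{equation}\label{eq:ratio}
\frac{\Pi(Y)}{L(1,\chi)}\ll_\theta\frac h{\log\Delta},\qquad \frac1{L(1,\chi)}\ll h\log\Delta.
\end{equation}

\subsection{The local decomposition}

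Fix $\Qbar\to\C_p$ again. The stable reduction of $C$ is smooth or consists of two elliptic curves meeting at a node. Let $i_p(C)$ be $0$ in the first case. In the second, let it be the thickness of the node for the valuation with $\ord p=1$. If $i_p(C)\ge a$, then the node persists modulo $p^a$, and $\mathcal A$ is a polarised product modulo $p^a$.

Let $I_p$ be the mean of $i_p(C^\sigma)$ over the conjugates of $C$. Let $\chi_{10}$ be the product of the squares of the ten even theta constants. For a period matrix $Z$ of $A$ put $\|\chi_{10}\|(A)=|\chi_{10}(Z)|(\det\im Z)^5$, and let $h_\infty$ be the mean of $-\log\|\chi_{10}\|(A^\sigma)$.

\begin{thm}[{Habegger--Pazuki \cite[Corollary 4.6 and proof of Proposition 4.9]{HP}}]\label{thm:HP}
We have
\[
10h=\tfrac16h_{\rm fin}+h_\infty+O(1)\quad\text{and}\quad h_{\rm fin}=12\sum_{p\in S(C)}I_p\log p.
\]
\end{thm}

\section{Mean values over torus orbits}\label{sec:count}

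Let $\Lambda$ be a CM lattice of size at most $X$, and let $B$ be the set of primes dividing the size. Let $R$ be an absolute constant, to be fixed in Section \ref{sec:arch}. We study the mean size of
\[
\cX(t\Lambda)=\{x\in t\Lambda\smallsetminus V_0;\ Q(x)=1,\ |x|\le R\}.
\]

We sort the vectors by their invariants $x_0$ and $\tau=Q_F(x_W)\in F^\times$. For given $x_0$, the components $x_W$ of vectors in $\Lambda$ form a coset of $\Lambda_W$. Let $\delta_\ell$ be the density of $Q_F$ at $\tau$ on its completion, with respect to a lattice $\cM\subset F$. The rational vectors with given invariants, if any, form a torsor under $T(\Q)$. The Tamagawa number of $T$ is $2$ \cite{Ono}. So unfolding gives the Siegel--Weil bound
\begin{equation}\label{eq:SW}
\Av\,\#\{x\in t\Lambda\text{ with invariants }x_0,\tau\}\ll\frac{\covol\cM}{\covol\Lambda_W}\cdot\frac1{L(1,\chi)}\prod_\ell L_\ell(1,\chi)\delta_\ell .
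\end{equation}
The right side does not depend on $\cM$. If $\ell\notin B$ and $\cM_\ell=\cO_{F,\ell}$, then $L_\ell(1,\chi)\delta_\ell$ is the number of ideals of $\cO_{E,\ell}$ of relative norm $(\tau)$. This is at most $(1+\ord_\ell\Nm\tau)^2$.

\subsection{Sparse lattices}

\begin{prop}\label{prop:sparse}
Let $\kappa\ge1$, and suppose that $d(\Lambda\cap U)\ge\kappa^2$ for every rational subspace $U\supset W$. Then
\[
\Av\,\#\cX(t\Lambda)\ll \frac{X^\epsilon\kappa^{-1/100}}{L(1,\chi)}.
\]
\end{prop}

In the proof $\lesssim$ stands for $\ll X^\epsilon$, and $d_W=d(\Lambda_W)$. The \emph{weight} of $(x_0,\tau)$ is
\[
d_W^{-1/2}\covol(\cO_F)\prod_{\ell\in B}\delta_\ell,
\]
with densities taken with respect to $\cO_F$. By \eqref{eq:SW} it suffices to show that the total weight is $\lesssim\kappa^{-1/100}$.

\begin{proof}[Proof in the quadratic case]
Here $\tau=1-Q(x_0)$. Let $d_1\mid d_2$ be the elementary divisors of $\Lambda_W$. For $M\ge1$ put
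\[
G=\gcd(M,d_1)\gcd(M,d_2),\qquad Z=d_W/G .
\]
Let $\Gamma$ be the projection to $V_0$ of $\{x\in\Lambda;\ \langle x,\Lambda_W\rangle\subset M\Z\}$. Pairing lifts gives a well-defined form $b:\Gamma\times\Gamma\to\Z/M\Z$.

Given $x_0$, take $M$ composed of primes in $B$ and maximal such that $x_0\in\Gamma$ and $b(x_0,x_0)=1$. A lift $x$ has $x_W\in M\Lambda_W^\vee$ and $Q(x_W)\equiv\tau\bmod M$. So $Z\tau/M$ is a non-zero integer, and $M\ll Z$. By (F4) the weight of $x_0$ is $\lesssim Z^{-1/2}$. By (F1) we may fix $M$.

Let $\Gamma'\subset\Gamma$ be a sublattice, and let $U_0$ be the span of its points in the ball of radius $2R$. Let $\Lambda^*\subset\Lambda$ be the preimage of $\Gamma'\cap U_0$. By (F2) the number of these points is
\begin{equation}\label{eq:ball}
\ll \bigl(d_W/d(\Lambda^*)\bigr)^{1/2}=\bigl(ZG/d(\Lambda^*)\bigr)^{1/2}.
\end{equation}
Since $d(\Lambda^*)\ge\kappa^2$ and $G\le M^2$, the total weight for $M$ is $\lesssim M/\kappa$.

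We show that it is also $\lesssim M^{-1/8}$, which completes the proof. Let $v$ be a shortest vector of $\Gamma$. If $|v|\ge M^{-1/8}$, there are $\ll M^{3/8}$ points, each of weight $\lesssim M^{-1/2}$.

Suppose that $|v|<M^{-1/8}$. Sort the lines $x_0+\Z v$ by $e=\gcd(M,b(v,v),b(x_0,v))$. By (F3) the equation $b(x_0,x_0)=1$ holds for a proportion $\lesssim(e/M)^{1/2}+|v|$ of the points of such a line in the ball. These lines lie in $\Gamma'=\{y\in\Gamma;\ e\mid b(y,v)\}$. Modulo $M$ the Gram matrix of $\Lambda^*$ is the direct sum of that of $\Lambda_W$ and that of $b$. Its kernel has at least $Ge$ elements, because $(M/e)v$ lies in the kernel of $b$. So $d(\Lambda^*)\ge Ge$. By \eqref{eq:ball} the lines with given $e$ have total weight $\lesssim M^{-1/2}+|v|$.
\end{proof}

For the quartic case we need a local lemma.

\begin{lem}\label{lem:pencil}
There is an absolute constant $c_0\ge2$ with the following property. Let $f,g\in\Z_\ell[y_1,\dots,y_4]$ have degree at most $2$, with $1,f,g$ linearly independent modulo $\ell$. Let $\epsilon>0$. Then there are at most $c_0$ cosets of sublattices of $\Z_\ell^4$, each of index at least $c_0^{1/\epsilon}$, whose complement contributes $O_\epsilon(1)$ to the density of $(f,g)$ at every value $(0,*)$.
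\end{lem}

\begin{proof}
First work over an algebraically closed field of characteristic $0$. We claim that every component $\Sigma$ of $\{f=0,\ df\wedge dg=0\}$ lies in a hyperplane. This is clear if $df=0$ on $\Sigma$. Otherwise $dg=-\theta\,df$ for a rational function $\theta$ on $\Sigma$, and $g$ takes a constant value $g_0$ on $\Sigma$. If $\theta$ is constant, then $\Sigma$ lies in the proper affine subspace $d(g+\theta f)=0$. If not, homogenise. A general $y\in\Sigma$ lies in the kernel of the quadratic form $g-g_0+\theta(y)f$. Hence two general points of $\Sigma$ are orthogonal for $f$, and $f$ vanishes on the span of $\Sigma$. This proves the claim.

The number of components is bounded by B\'ezout's theorem. So the critical set lies in $c_0$ hyperplanes, and the same holds in all large characteristics. As far as rational points are concerned, the hyperplanes may be taken rational.

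For $\ell$ large in terms of $\epsilon$ we take the preimages of the hyperplanes modulo $\ell$. Outside them $(f,g)$ is smooth modulo $\ell$ along $f=0$, and a fibre has at most $4\ell^2$ smooth points.

For each of the remaining primes choose $m$ with $\ell^m\ge c_0^{1/\epsilon}$. The admissible pairs $(f,g)$ form a compact set. So there is $s$ such that, for each pair, the set $\{f=0,\ df\wedge dg\equiv0\bmod\ell^s\}$ lies within $\ell^{-m}$ of $c_0$ hyperplanes. Indeed, a limit of counterexamples would contradict the claim over $\Q_\ell$. Outside these neighbourhoods Hensel's lemma bounds the density.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse} in the quartic case]
Here $V_0$ is a line. Put $m=1-Q(x_0)=\Tr\tau$. The denominator $D$ of $m$ divides $d_W$, so we may fix it. Then $Q(x_0)=d_0n^2/D$, where $d_0$ is fixed and $\gcd(d_0n,D)=1$. The number of $x_0$ is therefore
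\begin{equation}\label{eq:lines}
\ll\min\{D^{1/2},\ d_W^{1/2}/\kappa\}.
\end{equation}

\emph{Step 1: local decomposition.} Fix $x_0$ and $\ell\in B$. For a coset $\cC$ of a lattice in $W\otimes\Q_\ell$, write $Q_F$ in affine coordinates on $\cC$. Let $\cM(\cC)\subset F\otimes\Q_\ell$ be the lattice spanned by its non-constant coefficients. Choose a basis of $\cM(\cC)$ whose second vector has trace $0$. Then Lemma \ref{lem:pencil} applies to the coordinates of $Q_F$, with $f=0$ the equation $Q=m$.

Start from the coset attached to $x_0$ and apply the lemma repeatedly. This gives a tree of cosets that does not depend on $\tau$. It has $\ll J^\epsilon$ members of index at most $J$. The part of a member $\cC$ outside its children contributes $\ll\vol\cC/\vol\cM(\cC)$ to $\delta_\ell$.

Let $X_\ell$ be $\ell^{|\ord_\ell\Nm\tau|}$ times the $\ell$-part of the size. A coset of index $J$ contributes at most $X_\ell^{O(1)}J^{-1/32}$ to $\delta_\ell$. To see this, cover the fibre over $\tau$ by $X_\ell^{O(1)}$ sets
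\[
\Bigl\{\frac{1+a\vartheta}{1-a\vartheta}\,y;\ a\in\cO_{F,\ell}\Bigr\},
\]
where $\vartheta\in\ell\cO_E$ is purely imaginary and the $\ell$-part of its norm is $X_\ell^{O(1)}$. On the coset, some primitive affine function has absolute value at most $J^{-1/4}$. On each of our sets this function is, up to a unit, a polynomial of degree at most $4$ in the two coordinates of $a$. Its maximum is at least $X_\ell^{-O(1)}$, because the differences of points of the set span a lattice of index $X_\ell^{O(1)}$. Such a polynomial is at most $\varepsilon$ times its maximum only on a set of measure $\ll\varepsilon^{1/8}$ \cite[Lemma 2.4]{KT}.

So we may cut the tree at index $X_\ell^{O(1)}$. For each $\tau$ of non-zero weight and each $\ell\in B$, choose a member $\cC_\ell$ with the largest contribution. By (F1) there are $\lesssim1$ resulting tuples $(\cC_\ell)$ for each $x_0$. A tuple defines lattices $\Gamma\subset\Lambda_W$ and $\cM\subset F$, which agree with $\Lambda_W$ and $\cO_F$ outside $B$. Every $\tau$ assigned to it lies in $Q_F(\cC_\ell)$ for all $\ell$, and has weight $\lesssim\covol\cM/\covol\Gamma$.

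\emph{Step 2: determinants.} Let $\mathcal I$ be the trace dual of $\cM$. It contains $1$, since $\Lambda$ is integral. For $f\in\mathcal I$ the form $2\langle f\cdot,\cdot\rangle$ is integral on $\Gamma$. So is the linear form $2\langle fy,\cdot\rangle$ on $\Gamma_\ell$, for $y\in\cC_\ell$ with $Q_F(y)=\tau$. Border the Gram matrix of the first form by zero, one or two such linear forms and take determinants. We find that
\begin{equation}\label{eq:det}
64\,d(\Gamma)\Nm(f)^2,\qquad 64\,d(\Gamma)\Nm(f)^2m,\qquad 64\,d(\Gamma)\Nm(f)\Nm(\tau)\covol(\mathcal I)^2
\end{equation}
are integers. Let $M^{-1}\Z$ be the group generated by $\Nm(\mathcal I)$. Then $M$ is an integer, and $\covol(\mathcal I)^2=\Delta'/M^2$ for a positive integer $\Delta'$. Put $e=64d(\Gamma)\Delta'/M^2$. By \eqref{eq:det},
\begin{equation}\label{eq:e}
D\mid e,\qquad e\,\Nm(\tau)\in M\Z,\qquad\text{the weight of $\tau$ is }\lesssim e^{-1/2}.
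\end{equation}

\emph{Step 3: tuples with several values of $\tau$.} These values lie in one coset of $\cM$ and have the same trace. Write $\Tr\cM=M'\Z$. Their number is $\ll M'/\covol\cM$, so their total weight is $\lesssim M'd(\Gamma)^{-1/2}$. Taking $f=1/M'$ in \eqref{eq:det} gives $d(\Gamma)\gg DM'^4$. So the weight is $\lesssim(Dd_W)^{-1/4}$. By \eqref{eq:lines} the sum over $x_0$ is $\lesssim\kappa^{-1/2}$.

\emph{Step 4: the other tuples.} They give $\lesssim1$ values of $\tau$ for each $x_0$, each of weight $\lesssim D^{-1/2}$. Put $\kappa_1=\kappa^{1/100}$. By \eqref{eq:lines} we may assume that $d_W>\kappa D$ and $e\le\kappa_1^2D$. Then $M^2\ge d_W/e\ge\kappa/\kappa_1^2$.

Let $\mathfrak c$ be the part of the ideal $(\tau)$ supported above $B$. By (F1) we may fix it. By \eqref{eq:e} we have $\Nm\mathfrak c\ge M/e\ge J^{-2}$, where $J=D^{1/2}\kappa^{-1/5}$. It now suffices to show that $\mathfrak c$ contains $\lesssim J$ of our values $\tau$.

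Take a reduced basis $\omega_1,\omega_2$ of $\{\omega\in\mathfrak c;\ D\Tr\omega\in\Z\}$. Both vectors have length $\gg1/J$. So $\tau=a_1\omega_1+a_2\omega_2$ with $a_i\ll J$, and $J\gg1$. Put $b_i=D\Tr\omega_i$. We may assume $|b_2|\gg D/J\ge D^{1/2}$. The trace condition reads
\[
a_1b_1+a_2b_2=D-d_0n^2,\qquad n\ll D^{1/2}.
\]
For given $a_1$ put $g=\gcd(b_2,D-a_1b_1)$. Reducing modulo $b_2$ shows that there are $\lesssim\min\{g,J\}$ solutions. If there is one, then $g$ is coprime to $b_1$, because $\gcd(d_0n,D)=1$. So each divisor $g$ of $b_2$ arises from $\ll1+J/g$ values of $a_1$. The total is $\lesssim J$.
\end{proof}

\subsection{An upper bound sieve}

Let $V'\subset V_0$ be a rational subspace such that $U=V'^\perp$ has dimension at least $3$. Put $\Lambda_U=\Lambda\cap U$, and let $\pr$ be the projection to $V'$. Take $x'\in\pr\Lambda$, and suppose that the integer $m=d(\Lambda\cap V')(1-Q(x'))$ is non-zero. Let $\sigma_\ell$ be the density of $Q$ at $1$ on the completion of the coset $\cC=\{x\in\Lambda;\ \pr x=x'\}$. Fix a real embedding $\varphi$ of $F$.

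\begin{prop}\label{prop:sieve}
For every $\alpha\ge1$ there is $\eta=\eta(\alpha)\in(0,1)$ with the following property. Let $Y\ge2$, and suppose that
\begin{enumerate}
\item[(i)] $\Lambda$ has size at most $Y^\alpha$, and $N=2d(\Lambda)d(\Lambda\cap V')|m|\le Y^\eta$;
\item[(ii)] the non-zero vectors of $\Lambda_0\cap U$ have length at least $Y$, and $\tilde D\ge Y$ if $U=W$.
\end{enumerate}
Then for $0<\varrho\le R^2$ we have
\[
\Av\,\#\{x\in\cX(t\Lambda);\ \pr x=x',\ |\varphi(\tau)|\le\varrho\}\ll_\alpha\frac{\Pi(Y)}{L(1,\chi)}\Bigl(\frac{\varrho^{1/2}}{\covol\Lambda_U}\prod_{\ell\le Y}\sigma_\ell+Y^{-\eta}\Bigr).
\]
\end{prop}

\begin{proof}
Constants may depend on $\alpha$. We use exponents $\eta_0>\eta_1>\eta_2>\eta_3>\eta$. The first is a small constant, and each of the others is a sufficiently small multiple of the previous one. Add the primes dividing $N$ to $B$.

\emph{Step 1: coordinates.} Let $n$ be a system of integral affine coordinates on $\cC/\Lambda_W$. In the quadratic case put $z=n$.

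In the quartic case let $\Z[q]$ be the order of $P$ in $F$, and let $x_1$ generate $\Lambda/\Lambda_W$. Choose $\lambda_0\in\Z$ with $(q-\lambda_0)x_{1,W}\in\Lambda_W$. Then
\[
Q'(x)=\lambda_0Q(x_0)+\langle qx_W,x_W\rangle
\]
is an integral form on $\Lambda$, and we put $z=(n,Q')$. The coordinate $n$ is absent if $U=W$.

In all cases $z\in\Z^r$ with $1\le r\le3$, and on the quadric $Q=1$ it determines $(x_0,\tau)$. Let $\delta_\ell(z)$ be the density of $(Q,z)$ at $(1,z)$ on $\cC_\ell$. Its mean over $z\in\Z_\ell^r$ is $\sigma_\ell$. Let $\cB$ be the set of $z\in\Z^r$ with $|x_0|\le R$ and $0<|\varphi(\tau)|\le\varrho$, and put $\cV=(\tilde Dd(\Lambda_W)/d(\Lambda_U))^{1/2}$. By \eqref{eq:SW} our mean is
\begin{equation}\label{eq:mean}
\ll\frac1{L(1,\chi)\covol\Lambda_U}\cdot\frac1\cV\sum_{z\in\cB}\prod_\ell L_\ell(1,\chi)\delta_\ell(z).
\end{equation}

\emph{Step 2: distribution of $\cB$.} There is $v\ll\varrho^{1/2}$ such that
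\begin{equation}\label{eq:equi}
\cV^{-1}\#\{z\in\cB;\ z\equiv a\bmod d\}=vd^{-r}+O(Y^{-\eta_0})\qquad(d\le Y^{\eta_0}).
\end{equation}
It suffices to prove this for all $\varrho\ge0$ with $\tau=0$ allowed.

In the quadratic case $x_0$ runs over a coset of the projection of $\Lambda_U$ to $V_0$. By (ii) the dual of this lattice has minimum at least $Y/N$. So the lattice has a basis of vectors of length $\ll N/Y$. We count its points in a difference of two balls, and \eqref{eq:equi} follows. If $U=W$, then $Q'$ runs over an interval of length $2\varrho\tilde D^{1/2}$, and \eqref{eq:equi} is clear.

There remains the quartic case with $U=V$. Take $n$ linear and write $Q(x_0)=n^2/D$. Then $ND\in\Z$ and $D^{1/2}\ge Y/N$. Let $\lambda_1$ and $\lambda_2=\varphi(q)$ be the conjugates of $q$, and put $\gamma=(\lambda_1-\lambda_0)/D$. Our region is
\[
|n|\le RD^{1/2},\qquad|Q'+\gamma n^2-\lambda_1|\le\varrho\tilde D^{1/2}.
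\]
If $\tilde D>D^{1/4}$, we count for each $n$ separately. Suppose that $\tilde D\le D^{1/4}$. We have $Q(x_{1,W})\equiv-1/D\bmod1$ and $\Nm(q-\lambda_0)Q(x_{1,W})\in\langle P,\Lambda_W\rangle\subset\Z$. So $\gamma$ is an irrational root of a polynomial $D\gamma^2+b\gamma+b'$ with $b,b'\in\Z$ and discriminant $\tilde D$. With $\|\cdot\|$ the distance to $\Z$, this gives
\[
D\|k\gamma\|^2+k\tilde D^{1/2}\|k\gamma\|\ge1/N\qquad(k\ge1).
\]
Thus $\|k\gamma\|\gg D^{-3/4}$ for $k\le D^{1/8}$. Now \eqref{eq:equi} follows from the inequalities of Weyl and Erd\H os--Tur\'an, applied to $\gamma n^2/d$ with $n$ in a progression.

\emph{Step 3: singular vectors.} For $\ell\in B$ and $x\in\cC_\ell$ define $k_\ell(x)$ as follows. It is the valuation of $x_W$ in $P_\ell$ in the quadratic case, and that of $x_W\wedge qx_W$ in $\wedge^2P_\ell$ in the quartic case. It differs from the valuation of the jacobian of $(Q,z)$ by $O(\ord_\ell N)$. For $x\in t\Lambda$ put $M(x)=\prod_{\ell\in B}\ell^{k_\ell(t^{-1}x)}$.

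The condition $k_\ell\ge k$ forces $x_W$ into one of at most two sublattices of $P_\ell$ of index between $\ell^{k/2}$ and $\ell^{4k}$. This is clear in the quadratic case. In the quartic case write $x_W=\ell^sy$ with $y$ primitive. If $2s<k$, then $y$ is an eigenvector of $q$ modulo $\ell^{k-2s}$. So in any case $(q-\lambda_i)x_W\equiv0\bmod\ell^{k/2}$ for one of the conjugates $\lambda_i$ of $q$. This is a condition of the required index, because $q$ is not scalar on $P/\ell P$.

If $P'\subset P$ has index $J$, its preimage $\Lambda'\subset\Lambda$ satisfies $d(\Lambda'\cap U_1)\ge J$ for all $U_1\supset W$. Indeed, the projection of $\Lambda$ to $U_1$ lies in $(\Lambda'\cap U_1)^\vee$ and maps onto $P/P'$.

If $M(x)>Y^{\eta_3}$, then it has a divisor between $Y^{\eta_3}$ and $Y^{\alpha+1}$. By (F1) and Proposition \ref{prop:sparse} such $x$ contribute $\ll Y^{-2\eta}/L(1,\chi)$ to the mean. We discard them.

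Let $\delta_{\ell,k}$ be the part of $\delta_\ell$ with $k_\ell=k$. By Hensel's lemma it is periodic, with period and values $(\ell^{k+1}(N)_\ell)^{O(1)}$. For $\ell\nmid N$ the function $\delta_{\ell,0}$ counts smooth points of a fibre modulo $\ell$, so $\delta_{\ell,0}\ll1$. Only $O(1)$ primes of $B$ exceed $Y^{\eta_2}$. Let $B'$ consist of the others. In \eqref{eq:mean} we may now replace $\prod_{\ell\in B}\delta_\ell$ by
\[
w(z)=\sum_{M\le Y^{\eta_3}}\ \prod_{\ell\in B'}\delta_{\ell,\ord_\ell M}(z),
\]
where $M$ is composed of primes in $B'$.

\emph{Step 4: the primes in $B$.} Let $\ell\nmid N$, and let $s_\ell$ be the mean of $\delta_{\ell,0}$. We claim that
\begin{equation}\label{eq:local}
\delta_{\ell,0}=s_\ell+\psi_\ell+\varepsilon_\ell,\qquad \|\varepsilon_\ell\|_1\ll\ell^{-1/2},\qquad\|\varepsilon_\ell\|_\infty\ll1.
\end{equation}
Here either $\psi_\ell=0$, or $\ell^2\mid\tilde D$ and $\psi_\ell(z)=\pm\bigl(\frac{Q'+c(n)}\ell\bigr)$ for some function $c$.

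The lattice $\Lambda_U$ is unimodular at $\ell$, and $P_\ell=\Lambda_{W,\ell}^\vee$. The points with $k_\ell>0$ lie in two hyperplanes modulo $\ell$. So we may count all points of the fibres, at a cost $O(1/\ell)$ in $L^1$.

In the quadratic case the fibre is a conic in $x+\Lambda_W$. If $\Lambda_W$ is non-degenerate modulo $\ell$, it has $\ell+O(1)$ points unless $\tau\equiv0$. If $y$ is a non-zero vector in the radical, it has $\ell$ points unless the non-constant function $\langle x,y\rangle$ of $z$ vanishes. So \eqref{eq:local} holds with $\psi_\ell=0$.

In the quartic case with $U=V$ we fix $n$ with $n(n^2-D)\not\equiv0$. Then $P_\ell=\Lambda_{W,\ell}+\Z_\ell x_W$, which also holds if $U=W$. A non-zero Fourier coefficient of the distribution of $Q'$ is a sum over $\theta\in\mathbb F_\ell$ of normalised Gauss sums of multiples of $Q'+\theta Q$ on $x+\Lambda_W$. Such a Gauss sum vanishes unless $(q+\theta)x_W\in(q+\theta)\Lambda_W+\ell P$. If it does not vanish, its modulus is $\ell^{-u/2}$, where $u$ is the rank of $q+\theta$ on $P/\ell P$. We have $u\ge1$, and $u=4$ for all but two $\theta$. If $u=1$ does not occur, the coefficients are $O(1/\ell)$. Parseval's identity then gives \eqref{eq:local} with $\psi_\ell=0$.

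If $u=1$ for some $\theta$, then on the slice $Q'+\theta Q$ equals $ay^2+c(n)$ or $y$ modulo $\ell$. Here $y$ is a non-constant affine function, and $a\ne0$ does not depend on $n$. The values of $y$ on the quadric are uniform up to a factor $1+O(1/\ell)$. This gives \eqref{eq:local}, with $\psi_\ell$ a Legendre symbol in the first case. Moreover $q+\theta$ maps a saturated sublattice of rank $3$ into $\ell P$. Each eigenspace has dimension $2$ and meets its span. So both eigenvalues are divisible by $\ell$, and $\ell^2\mid\tilde D$. The claim is proved.

We deduce that for $d\le Y^{\eta_3}$ free of primes in $B$,
\begin{equation}\label{eq:level}
\frac1\cV\sum_{z\in\cB,\ z\equiv a\bmod d}w(z)=v\,\bar w\,d^{-r}+O(Y^{-\eta_3}),\qquad \bar w\le\prod_{\ell\in B'}\sigma_\ell,
\end{equation}
where $\bar w$ is the mean of $w$. Fix $M$, and expand the factors with $\ell\nmid MN$ by \eqref{eq:local}. This gives $\ll Y^\epsilon$ terms. In each term let $M_1$ and $M_2$ be the products of the primes at which we chose $\psi_\ell$ and $\varepsilon_\ell$.

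If $M_2>Y^{\eta_2}$, choose a divisor of $M_2$ between $Y^{\eta_2}$ and $Y^{2\eta_2}$. Use \eqref{eq:equi} and the $L^1$ bound at its primes, and the supremum at all others. The term is $\ll Y^{O(\eta_3)-\eta_2/2}$.

If $M_2\le Y^{\eta_2}$ and $M_1>Y^{\eta_1}$, apply the P\'olya--Vinogradov inequality to the sum over $Q'$ in each class modulo the period of the other factors. Since $M_1\le\tilde D^{1/2}$, the term is $\ll Y^{O(\eta_2)}M_1^{-1/3}$.

All other terms have period $Y^{O(\eta_1)}$, so \eqref{eq:equi} applies. Their mean is $0$ unless $M_1=M_2=1$. This proves \eqref{eq:level}.

\emph{Step 5: the other primes.} We use the method of Erd\H os and Shiu \cite{Shiu}. For $\ell\notin B$ put $\rho_\ell=L_\ell(1,\chi)\delta_\ell$ and $e_\ell=\ord_\ell\Nm\tau$. Then $\rho_\ell\le(1+e_\ell)^2$, with equality if $e_\ell=0$, and $\rho_\ell$ depends only on $z\bmod\ell^{e_\ell+1}$. By (F3) the condition $e_\ell\ge k$ has density at most $2\ell^{-\lceil k/2\rceil}$. Also $\nu=\prod_{\ell\notin B}\ell^{e_\ell}\le Y^{O(1)}$.

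Put $y=Y^{\eta_3/100}$ and $y_s=y^{1/s}$, and let $\nu_s$ be the $y_s$-smooth part of $\nu$. Given $z$, take the least $s\ge1$ with $\nu_s\le y$. The primes above $y_s$ contribute a factor at most $\exp(O(s))$ to $\prod\rho_\ell$. If $s=1$, put $b=\nu_1$. Otherwise choose a $y_{s-1}$-smooth $b$ with $\nu_s\mid b\mid\nu$ and $y<b\le y^2$.

For given $s$ and $b$, we sum $w\prod_{\ell\le y_s}\rho_\ell$ over the $z$ for which $b\mid\nu$ and $\nu/b$ has no prime factor up to $y_s$. Fix $z$ modulo $b^2$, and apply Selberg's sieve with level $y^2$ using \eqref{eq:level}. After division by $\cV$, the sum is $\ll v\bar w$ times the mean of the same expression without $w$ over $\widehat\Z^r$, plus $O(y^{-50})$.

Let $\lambda$ be a large constant. If $s>1$ and $\log y_s\ge10\lambda$, sum these means over $b$ by Rankin's trick with exponent $\lambda/\log y_{s-1}$. The sum is
\[
\ll_\lambda \exp(-\lambda s)\prod_{\ell\le y_s,\ \ell\notin B}L_\ell(1,\chi)\sigma_\ell .
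\]
The same bound is clear for $s=1$. Extending the product to $\ell\le Y$ costs a factor $(2s)^{O(1)}$. So the sum over $s$ converges if $\lambda$ is large, and the error terms add up to $O(1/y)$. If $s>1$ and $\log y_s<10\lambda$, there are $\ll Y^\epsilon$ values of $b$, and $b\mid\nu$ has density $\ll y^{-1/2}$. As $\prod\rho_\ell\ll Y^\epsilon$, these $z$ contribute $O(y^{-1/3})$.

Insert the result into \eqref{eq:mean}. Since $\sigma_\ell\asymp1$ at the $O(1)$ primes of $B\smallsetminus B'$, the proposition follows.
\end{proof}

\subsection{The singular series}\label{sec:sing}

We return to the lattice $L$. Let $w_1,w_2,\dots$ be a Minkowski reduced basis of $L_0$, with lengths $\mu_1\le\mu_2\le\dots$. Let $V_i$ be the span of $w_1,\dots,w_i$ for $i\ge1$, and $\pr_i$ the projection to it. Put $D_i=d(L\cap V_i)\asymp(\mu_1\cdots\mu_i)^2$. We also put $\pr_0=0$ and $D_0=1$.

Fix $j\le2$, with $j\le1$ in the quartic case, and fix $Y\ge\max\{2,\mu_1,\dots,\mu_j\}$. For $x\in L$ put $x'=\pr_jx$, and for $i\le j$ put
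\[
n_i=\langle x,w_i\rangle,\qquad m_i=D_i\bigl(1-Q(\pr_ix)\bigr).
\]
We call $x$ and $x'$ \emph{regular} if $m_1\cdots m_j\ne0$, and \emph{split} if moreover $j=2$ and $-m_2$ is a square. For regular $x'$ let $\sigma_\ell$ be as in Proposition \ref{prop:sieve}, with $V'$ the image of $\pr_j$. Put
\[
\fS(x')=\max_p\prod_{\ell\le Y,\ \ell\ne p}\sigma_\ell .
\]

\begin{lem}\label{lem:sing}
Let $x'$ run over the regular vectors with $|x'|\le R$. Then
\[
\sum_{x'\text{ not split}}\fS(x')\ll D_j^{1/2},\qquad\text{and for $j=2$}\qquad\sum_{x'\text{ split}}\fS(x')\ll D_2^{1/2}\mu_2^{-1/2}\log Y.
\]
\end{lem}

\begin{proof}
All our majorants for $\sigma_\ell$ will be $\gg1$, so omitting one prime is harmless. If $j=0$, then $\sigma_\ell=1+O(\ell^{-2})$.

If $j=1$, then $L\cap U$ has three bounded elementary divisors, and they are units at odd $\ell$. So $\sigma_\ell\le1+O(1/\ell)$, by (F4) and a point count modulo $\ell$. For $\ell\nmid2m_1$ the count gives $\sigma_\ell=1+O(\ell^{-2})$. As $m_1=D_1-n_1^2$, the function $\prod_{\ell\mid m_1}(1+O(1/\ell))$ has bounded mean over $|n_1|\le R\mu_1$. This settles the case $j=1$.

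Let $j=2$. Let $g$ be the greatest common divisor of the integers $\langle w_i,w_k\rangle-n_in_k$. It divides $m_1$ and $D_2$. We claim that
\begin{equation}\label{eq:g}
\sigma_\ell\le\bigl(1+O(1/\ell)\bigr)(1+\ord_\ell g)^{O(1)}.
\end{equation}
Let $\ell$ be odd. If $\ell\nmid D_2$, argue as for $j=1$. If $\ell\mid D_2$ and the quadric is smooth modulo $\ell$, it has $\ell^2+O(\ell)$ points, or it is empty or a pair of parallel planes. In the last case $L\cap V_2$ is totally isotropic and $n_1\equiv n_2\equiv0$, so $\ell\mid g$.

A singular point is a vector of norm $1$ in $L\cap V_2$ modulo $\ell$. If there is one, $L\cap U$ has elementary divisors $1,1,\ell^b$ with $b=\ord_\ell D_2$. In (F4) we then have $|A_i|\ll\min\{1,\ell^{(b-i)/2}\}$. If $A_i\ne0$, then $x^*$ lies in $L\cap V_2$ modulo $\ell^i$, and so $\ord_\ell g\ge\min\{i-1,b\}$. This proves \eqref{eq:g}. For $\ell=2$ the argument is the same, with exponents changed by $O(1)$.

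The moments of the number of divisors of $g$ are bounded. Indeed, put $\hat e=\prod_\ell\ell^{\lceil\ord_\ell(e)/2\rceil}$. By (F3) the condition $e\mid g$ holds for a proportion $\ll e^\epsilon(\mu_1^{-1}+\hat e^{-1})(\mu_2^{-1}+\hat e^{-1})$ of the pairs $(n_1,n_2)$. The sum of these bounds over $e\mid D_2$ with $e\ll\mu_1^2$ is $O(1)$. So $\prod_{\ell\mid2m_1}\sigma_\ell$ has bounded mean square.

Now fix $n_1$ and let $\ell\nmid2m_1$. Our quadrics are parallel hyperplane sections of a threefold with smooth projective closure modulo $\ell$. Each has $\ell^2+O(\ell)$ points. At most two have a singular point, which is a node. Let $\sigma^*_\ell$ be the supremum of $\sigma_\ell$ on the class of $n_2$ modulo $\ell$. Then $\sigma_\ell^*=1+O(1/\ell)$, and its mean is $1+O(\ell^{-2})$. If also $\ell\nmid m_2D_2$, then $\sigma_\ell=1+\bigl(\frac{-m_2}\ell\bigr)/\ell$. So for $x'$ not split, Lemma \ref{lem:euler} gives
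\[
\prod_{\ell\le Y,\ \ell\nmid2m_1}\sigma_\ell\ll\prod_{\ell\le\mu_2,\ \ell\nmid2m_1}\sigma_\ell^*.
\]

The right side has bounded mean square over $n_2$. To see this, write $\sigma_\ell^{*2}(1+a/\ell)=1+f_\ell/\ell$, with a constant $a$ such that $0\le f_\ell\ll1$. Rankin's trick gives
\[
\prod_{\ell\le\mu_2}\Bigl(1+\frac{f_\ell}\ell\Bigr)\ll\sum_{k\le\mu_2\text{ squarefree}}\ \prod_{\ell\mid k}\frac{f_\ell}\ell .
\]
Each summand has period at most $\mu_2$, so its mean is at most twice its complete mean. The first bound of the lemma now follows from the Cauchy--Schwarz inequality.

If $x'$ is split, then $\fS(x')\ll\mu_2^\epsilon\log Y$. With $-m_2=y^2$ we have
\[
(D_1n_2-\langle w_1,w_2\rangle n_1)^2-D_1y^2=D_2m_1\ne0 .
\]
So there are $\ll\mu_2^\epsilon$ values of $n_2$ for each $n_1$. This gives the second bound.
\end{proof}

\subsection{Choice of parameters}\label{sec:par}

Let $\Delta$ be large. By Lemmas \ref{lem:size} and \ref{lem:red} there are absolute constants $c_1\ge1$ and $\theta_2\in(0,1)$ with the following properties. The lattices of these lemmas have size at most $\Delta^{c_1}$. In the quadratic case $\mu_3\ge\Delta^{\theta_2}$, and in the quartic case $\max\{\mu_1,\tilde D\}\ge\Delta^{2\theta_2}$.

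Let $\beta>0$ be a small constant, and put
\[
\theta_1=\tfrac1{100}\min\{\beta,\ \theta_2\,\eta(c_1/\theta_2)\},\qquad \theta_0=\tfrac1{100}\theta_1\,\eta(c_1/\theta_1).
\]
Take $j=2$ if we are in the quadratic case and $\mu_2\le\Delta^{\theta_1}$. Otherwise take $j=1$ if $\mu_1\le\Delta^{\theta_0}$, and $j=0$ if not. Put $Y=\Delta^{\theta_j}$ and $\eta=\eta(c_1/\theta_j)$. Then
\begin{equation}\label{eq:Dj}
D_j\le\min\{Y^{\eta/25},\Delta^\beta\},
\end{equation}
and $\tilde D\ge Y^2$ in the quartic case with $j=1$. So Proposition \ref{prop:sieve} applies to $L$ and each regular $x'$ with $|x'|\le R$. There are $\ll D_j^{1/2}$ such $x'$. For $j=2$ the constants in the proposition do not depend on $\beta$.

\section{Archimedean estimates}\label{sec:arch}

\subsection{The cusp form of weight $10$}

For $x\in L$ put $r(x)=|\varphi(Q_F(x_W))|$, where $\varphi$ is the embedding at which $Q_F$ is negative. Then $|x|^2=Q(x)+2r(x)$. For an elliptic curve $\cE$ let $y(\cE)$ be the largest imaginary part of a period ratio.

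\begin{lem}\label{lem:chi}
There is an absolute constant $R_0\ge1$ with the following property. Put
\[
\Sigma(A)=\sum_{x\in L\text{ regular},\ Q(x)=1}\log^+\frac{R_0}{r(x)} .
\]
Then
\[
-\log\|\chi_{10}\|(A)\le O(1+\Sigma(A))+2\log D_j+\frac{15}{11}\cdot\frac{2\pi}{\mu_1}\bigl(y(\cE_+)+y(\cE_-)\bigr).
\]
The last term occurs only if $\mu_1$ is an integer, and then $\cE_\pm$ are the elliptic curves attached to $w_1$. If $A$ is simple, the last two terms may be omitted.
\end{lem}

\begin{proof}
Let $Z=\left(\begin{smallmatrix}z_1&z_{12}\\z_{12}&z_2\end{smallmatrix}\right)$ be a Siegel reduced period matrix. Its imaginary parts satisfy $0\le2y_{12}\le y_1\le y_2$ and $y_1\ge\sqrt3/2$. By \cite[Proposition 5.6]{HP},
\begin{equation}\label{eq:chi}
-\log\|\chi_{10}\|(A)\le2\pi(y_1+y_2-y_{12})+2\log^+|z_{12}|^{-1}+O(1).
\end{equation}
In Humbert's coordinates $x=(a,b,c,d,e)$ we have
\[
r(x)=\frac{|\lambda(x)|^2}{\det\im Z},\qquad\lambda(x)=az_1+bz_{12}+cz_2+d(z_{12}^2-z_1z_2)+e .
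\]
If $A$ is simple, then $Q(w_1)$ is not a square and all vectors are regular.

Consider $x=(0,1,0,0,0)$. If it is regular, then $\log^+|z_{12}|^{-1}\ll1+\Sigma(A)$. If $m_i=0$, then $v=D_i(x-\pr_ix)$ is a non-zero isotropic vector of $L$. For such a vector $\lambda(v)$ is an integer multiple of an automorphy factor, so $|\lambda(v)|\ge1$. Hence $|z_{12}|\ge1/D_i\gg1/D_j$.

It remains to bound the first term of \eqref{eq:chi}. It is $\ll1+\Sigma(A)$ as soon as we find $\gg y_2-O(1)$ regular vectors of norm $1$ with $r(x)\ll1$.

Suppose that $y_2\le3y_1$. Fix a finite set of integer points on $b^2-4ac=1$, such that a polynomial of degree at most $4$ vanishing on it vanishes on the whole quadric. The vectors $(a,b,c,0,e)$ with $(a,b,c)$ in this set and $|e|\le y_2$ have $r(x)\ll1$. Suppose that none is regular for a given $e$. Then some $Q(\pr_ix)-1$ is a constant multiple of $b^2-4ac-1$. As $Q\circ\pr_i$ is semi-definite, the multiple is $0$, and $e^2Q(\pr_i(0,0,0,0,1))=1$. This happens for at most four values of $e$.

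Suppose that $y_2>3y_1$. There are $\gg y_2$ vectors $(a,1,0,0,e)$ with $|a|\le10(y_2/y_1)^{1/2}$ and $|e|\le10(y_1y_2)^{1/2}$, and all have $r(x)\ll1$. At least half are regular, unless some $m_i$ vanishes identically in $a$ and $e$. In that case $c=d=0$ on $V_i$. So $i=1$ and $\pm w_1=(a',N,0,0,e')$ with $N=\mu_1$.

Now $a'z_1+Nz_{12}+e'=0$, and $w_1$ preserves the line $\{0\}\times\C$. The periods on this line are generated by $1$ and $a'z_{12}+Nz_2$. So one of the curves $\cE_\pm$ has $y(\cE_\pm)\ge Ny_*$, where $y_*=y_2-y_{12}^2/y_1$. Since $y_*\ge\frac{11}4y_1$, we get $y_1+y_2-y_{12}\le y_1+y_*\le\frac{15}{11}y_*$.
\end{proof}

We fix $R=(1+2R_0)^{1/2}$.

\subsection{The finite places carry the height}

\begin{prop}\label{prop:fin}
If $\Delta$ is large, then $h_{\rm fin}\gg h$. If moreover $A$ is simple, then $|h_\infty|\ll h/\log\Delta$.
\end{prop}

\begin{proof}
For $x\in\cX(tL)$ the number $\tau$ is non-zero, with bounded conjugates and denominator $\Delta^{O(1)}$. So $r(x)\ge\Delta^{-O(1)}$. Apply Proposition \ref{prop:sieve} with $\varrho=2^{-i}R_0$, and sum over $i$ and $x'$. By Lemma \ref{lem:sing} and \eqref{eq:ratio}, the contributions to the mean of $\Sigma(A^\sigma)$ are
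\begin{equation}\label{eq:Sigma}
O_\beta(h/\log\Delta)\ \text{ from the non-split }x,\qquad O(\mu_2^{-1/2}h)\ \text{ from the split }x .
\end{equation}
The cusp form is bounded, so $h_\infty\ge-O(1)$. With Lemma \ref{lem:chi} this proves the second claim.

Suppose that $N=\mu_1$ is an integer. Then $N\ge2$, because $A$ is a jacobian. The formula for the Faltings height of an elliptic curve with potentially good reduction shows that the mean of $2\pi y(\cE_\pm^\sigma)$ is at most $12.1\,h(\cE_\pm)+O(1)$. Also $h(\cE_+)+h(\cE_-)\le h+\log N$. So the last term in Lemma \ref{lem:chi} has mean at most $8.3h+O(1)$.

Let $\beta$ be small and let $\mu^*$ be a large absolute constant. By \eqref{eq:Dj}, \eqref{eq:Sigma} and Proposition \ref{prop:height} we have $h_\infty\le9h$ for large $\Delta$, unless $j=2$ and $\mu_2\le\mu^*$. Apart from this case, Theorem \ref{thm:HP} gives $h_{\rm fin}\gg h$.

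In the remaining case the Gram matrix of $w_1,w_2$ belongs to a fixed finite set. So the conjugates of $(A,w_1,w_2)$, with a level structure, lie on a fixed finite union $\mathcal S$ of Shimura curves. We keep only the components whose general point is a jacobian. Let $\mathcal D$ be the reduced divisor of polarised products on $\mathcal S$.

The divisor $\mathcal D$ meets every component. Otherwise the universal cover of a component would lift to Teichm\"uller space. Its image in the Siegel space is a Kobayashi geodesic, so the component would be both a Shimura curve and a Teichm\"uller curve. M\"oller \cite{Mol} has shown that there is no such curve in genus $2$.

So $\mathcal D$ is ample on the smooth compactification of $\mathcal S$, and $h\ll1+h_{\mathcal D}(A)$ for an associated Weil height. The numbers $i_p\log p$ are local heights for the divisor of stable curves with a separating node. The pull-back of this divisor contains $\mathcal D$. So the finite places contribute $\ll1+h_{\rm fin}$ to $h_{\mathcal D}(A)$.

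Near a complex point of $\mathcal D$, the square of the distance to it is $\asymp r(x)$ for a vector $x$ of norm $1$. The vector $x-\pr_2x$ is non-zero and orthogonal to a negative plane, so $m_2>0$. Thus $x$ is regular and not split. By \eqref{eq:Sigma} the infinite places contribute $O(h/\log\Delta)$. Hence $h_{\rm fin}\gg h$ in this case too.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

Only finitely many CM curves have $\Delta$ below a given bound. Indeed, there are finitely many orders $\cO$ and finitely many lattices for each. Each surface has finitely many principal polarisations up to isomorphism, and Torelli's theorem applies.

\begin{proof}[Proof of Theorem \ref{thm:disc}]
We may assume that $\Delta$ is large. The inequalities are Propositions \ref{prop:height} and \ref{prop:fin}. The asymptotic formula follows from Theorem \ref{thm:HP} and the second claim of Proposition \ref{prop:fin}.
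\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Delta$ be large and $S=S(C)$. Propositions \ref{prop:height} and \ref{prop:fin} give an absolute constant $c_2>0$ with
\begin{equation}\label{eq:lower}
\sum_{p\in S}I_p\log p\ge c_2h\quad\text{and}\quad h\ge c_2\log\Delta .
\end{equation}
In particular $S$ is not empty. We use the parameters of Section \ref{sec:par} with $\beta=c_2^2/20$. From now on constants may depend on this absolute $\beta$.

Consider one orbit as in Section \ref{sec:galois}. Let $\pi(p,k)$ be the proportion of its members with $i_p\ge a_k$. The mean of $i_p$ on the orbit is at most
\[
\frac2{p-1}+\sum_{k\ge1}\pi(p,k),
\]
and $\sum_{p\in S}(\log p)/(p-1)\ll\log(2\#S)$.

If $\pi(p,k)>0$, apply Lemma \ref{lem:red} to a member with $i_p\ge a_k$. We obtain a lattice $\Lambda$ with $\pi(p,k)\le\Av\,\#\cX(t\Lambda)$ and $p^k\le\Delta^{c_1}$. Call $p$ \emph{exceptional} if $p=2$, or if the $p$-part of $\tilde D(L)d(L_0)$ exceeds $Y^{\eta/100}$. The number of exceptional primes is at most an absolute constant $c_3$. We divide the pairs $(p,k)$ with $\pi(p,k)>0$ into three classes.

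\emph{First class.} Here $p^k\le(D_j)_p^6$, or $p$ is exceptional and $p^k\le\Delta^{\beta/c_3}$. We use $\pi(p,k)\le1$. By \eqref{eq:Dj} these pairs contribute at most $7\beta\log\Delta\le c_2h/2$ to $\sum\pi(p,k)\log p$.

\emph{Second class.} This consists of the other pairs for which $p$ is exceptional or $d(\Lambda)>Y^{\eta/2}$. We claim that $d(\Lambda\cap U)$ exceeds a fixed power of $\Delta$ for all $U\supset W$. For exceptional $p$ this is Lemma \ref{lem:red}(ii). Otherwise note that $[\Lambda:\Lambda_0\oplus\Lambda_W]$ divides $d(L_0)$. So $d(\Lambda)$ divides $d(L_0)^3d(\Lambda\cap U)$. As $d(\Lambda)/16$ is a power of $p$, the claim follows. Proposition \ref{prop:sparse} and \eqref{eq:ratio} now give $\pi(p,k)\ll h\Delta^{-c_4}$ with an absolute $c_4>0$.

\emph{Third class.} For the remaining pairs $\Lambda$ satisfies the hypotheses of Proposition \ref{prop:sieve}. Indeed $\Lambda_0=L_0$ and $\tilde D(\Lambda)\ge\tilde D(L)Y^{-\eta/100}$. Since $\Lambda$ is definite, every $x\in\cX(t\Lambda)$ has $m_i>0$. So $x'$ is regular and not split. It lies in $\pr_jL$, because $L_p$ is unimodular. For $\ell\ne p$ the densities $\sigma_\ell$ are those of $L$. With \eqref{eq:ratio} we obtain
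\begin{equation}\label{eq:third}
\pi(p,k)\ll\frac h{\log\Delta}\Bigl(D_j^{-1/2}\sum_{x'}\fS(x')\,\nu_{p,k}(x')+Y^{-\eta/2}\Bigr).
\end{equation}
Here $\nu_{p,k}(x')=\sigma_p\cdot(D_j/d(\Lambda_U))_p^{1/2}$, and $\sigma_p$ is the density for $\Lambda$.

If $p\nmid D_jm_j$, then $\Lambda_U$ is an orthogonal summand at $p$. So $p^{2k}\mid d(\Lambda_U)$ by Lemma \ref{lem:red}(ii). The quadric is smooth modulo $p$, so $\sigma_p\le2$ and $\nu_{p,k}(x')\le2p^{-k}$. In general (F4) gives $\sigma_p\ll(d(\Lambda_U))_p^{1/3}$, and $p^k\mid d(\Lambda_U)$. Hence $\nu_{p,k}(x')\ll(D_j)_p^{1/2}p^{-k/6}\le p^{-k/12}$. For each $x'$ the sum over the third class is therefore
\[
\sum_{p,k}\nu_{p,k}(x')\log p\ll\sum_{p\in S}\frac{\log p}p+\sum_{p\mid D_jm_j}\frac{\log p}{p^{1/12}}\ll\log(2\#S)+(\log\Delta)^{11/12}.
\]
We insert this into \eqref{eq:third} and sum over $x'$ with Lemma \ref{lem:sing}.

Now add the three classes and compare with \eqref{eq:lower}. After division by $h$ we find, for an absolute $c_5>0$,
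\[
1\ll\frac{\log(2\#S)}{\log\Delta}+(\log\Delta)^{-1/12}+\#S\cdot\Delta^{-c_5}.
\]
For small $c$ and large $\Delta$ this is impossible if $\#S<\Delta^c$.

Finally, all constants are effective. We have not used Siegel's theorem. In Lemma \ref{lem:pencil} the bound on the characteristic comes from elimination theory, and the exponent $s$ can be found by a finite search for each remaining prime. The height comparisons in Proposition \ref{prop:fin} concern finitely many explicitly given curves.
\end{proof}

\end{document}
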